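# A Constant-Competitive Algorithm for Online Machine Minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jobs with hard deadlines arrive online and must all be completed on identical machines, with preemption and migration. Let $m$ be the number of machines needed offline. Whether $O(m)$ machines suffice online has been open since the work of Phillips, Stein, Torng and Wein (1997). The best previous bound is $O(m\log\log m)$. We give a deterministic polynomial-time algorithm that uses $6m$ machines if $m$ is known and $17m$ machines if it is not.

## 1. Introduction

Job $j$ has a release date $r_j\ge 0$, a deadline $d_j$ and a processing time $p_j>0$, all revealed at time $r_j$. It must be processed for $p_j$ time units in its window $I_j=[r_j,d_j)$. Its *laxity* is $\ell_j=|I_j|-p_j\ge0$. Machines have unit speed and run one job at a time. Jobs may be preempted and migrated at any moment, but no job may run on two machines at once. The goal is to meet all deadlines with few machines.

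### Previous results

| Authors | Competitive ratio |
|---|---|
| Phillips, Stein, Torng, Wein [1] | $O(\log(p_{\max}/p_{\min}))$ |
| Chen, Megow, Schewior [2] | $O(\log m)$ |
| Azar, Cohen [3] | $O(\log m/\log\log m)$ |
| Im, Moseley, Pruhs, Stein [4] | $O(\log\log m)$ |
| **This paper** | **6 if $m$ is known, 17 otherwise** |

Constant ratios were known for special cases, including laminar and agreeable windows [2]. There is a lower bound of $5/4$ even when $m$ is known [1]. Without migration, no function of $m$ bounds the number of machines that a deterministic online algorithm needs [5].

Im et al. [4] describe the existence of a constant ratio as a big open problem. To our knowledge their bound has not been improved, and their algorithm is still used as a subroutine in work from December 2026 [6].

### Our result

**Theorem 1.** There are deterministic online algorithms that meet every deadline using

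1. at most $6m$ machines, if the offline optimum $m$ is given in advance;
2. at most $17m$ machines, with no advance information.

For real-valued input, both use finitely many preemptions. For integer input encoded in binary, both run in polynomial time.

### Approach and credit

Our approach resembles the region framework of Chen, Eberle, Megow, Schewior and Stein [7] for throughput maximization with commitment. They treat a job's slack as a scarce resource that is spent on later arrivals. They account for it through *regions* that are defined independently of the actual schedule. Their analysis then splits into a proof that the reservations let jobs finish, and a volume argument against the optimum. In the latter, giving up a constant fraction of the slack costs a constant stretch of time.

Our analysis has a similar division, with a new kind of region. For each job $j$ and each capacity $x$, the region is the set of past times that is most overloaded by $j$ and the jobs released after it. These regions depend only on the input. Section 2 shows how to allocate processing according to the growth of their overloads, so that every job exceeds a prescribed idle budget by only a constant factor. Section 3 gives the volume argument, which lets us shrink the budgets beforehand. Sections 4 and 5 turn the allocations into a schedule.

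Ordering jobs by release date and spreading a job's laxity over capacity levels are ideas from [2]. Enlarging a set of times to bound the optimum also appears in [2, 4]. The uncrossing in Lemma 3(a) is a standard supermodularity argument (see [8]), and Section 4 uses a derandomized form of the standard shifted-doubling technique. The main new ingredient is the allocation rule (3) and its analysis.

### Notation

We write $z^+=\max\{z,0\}$, and $|T|$ for the length of a set of times $T$. Jobs are numbered in order of arrival, so $r_1\le\dots\le r_n$.

A *slot* is a nonempty interval $S=[t,t')$, $t\ge0$, with no release date or deadline in its interior. An *allocation rule* specifies an amount $y_j(S)$ for every slot $S$ and every $j$ with $S\subseteq I_j$. The rule is *online* if these amounts depend only on $S$ and the jobs released by time $t$.

## 2. Allocation with idle budgets

In this section, job $j$ is described by its window $I_j$, a *width* $w_j>0$ and a *budget* $b_j\ge0$. It asks to be processed at rate $w_j$ throughout its window, and tolerates a total shortfall of $w_jb_j$.

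**Theorem 2.** Let $\mu\ge0$ and $M>0$. Suppose that every finite union $T$ of bounded intervals satisfies

$$\sum_j w_j\bigl(|T\cap I_j|-b_j\bigr)^+\le \mu|T|. \tag{1}$$

Then there is an online allocation rule such that:

- (i) $0\le y_j(S)\le w_j|S|$ for every slot $S\subseteq I_j$.
- (ii) $\sum_{j:\,S\subseteq I_j}y_j(S)\le(\mu+M/2)\,|S|$ for every slot $S$.
- (iii) For every finite partition $\mathcal P$ of $I_j$ into slots,
$$\sum_{S\in\mathcal P}\bigl(w_j|S|-y_j(S)\bigr)\le\Bigl(1+\frac{\mu}{M}\Bigr)w_jb_j .$$

### 2.1 Overloads

For a set $G$ of jobs, let
$$c_G(s)=\sum_{i\in G:\ s\in I_i}w_i,\qquad B(G)=\sum_{i\in G}w_ib_i .$$
For $1\le j\le n+1$, a time $t\ge0$ and a capacity $x\in\mathbb R$, define the *overload*

$$V_j(t,x)=\max_{G\subseteq\{j,\dots,n\}}\left\{\int_0^t\bigl(c_G(s)-x\bigr)^+ds-B(G)\right\}.$$

Negative capacities are allowed, and jobs remain in the definition after their deadlines. Equivalently,

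$$V_j(t,x)=\max_{T\subseteq[0,t)}\Bigl\{\sum_{i\ge j}w_i\bigl(|T\cap I_i|-b_i\bigr)^+-x|T|\Bigr\}, \tag{2}$$

where $T$ ranges over finite unions of intervals. Indeed, both expressions equal the maximum over pairs $(G,T)$ of $\sum_{i\in G}w_i(|T\cap I_i|-b_i)-x|T|$. The maximizers in (2) are the regions mentioned in the introduction.

For an interval $S=[t,t')$, let
$$\Delta_j(S,x)=V_j(t',x)-V_j(t,x).$$

**Lemma 3.**

- (a) If $j\le j'$ and $x\le x'$, then $\Delta_j(S,x)\ge\Delta_{j'}(S,x')$.
- (b) $\Delta_j(S,x)\ge\Delta_{n+1}(S,x)=|S|(-x)^+$. If $x\ge\mu$, then $\Delta_j(S,x)=0$.
- (c) For a slot $S\subseteq I_j$, put $e_j(S,x)=\Delta_{j+1}(S,x-w_j)-\Delta_j(S,x)$. Then $e_j(S,x)\ge0$. Moreover, for every $x$ and every finite partition $\mathcal P$ of $I_j$ into slots,
$$\sum_{S\in\mathcal P}e_j(S,x)\le w_jb_j .$$

*Proof.* (a) We must show that
$$V_j(t,x)+V_{j'}(t',x')\le V_j(t',x)+V_{j'}(t,x').$$
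Let $G$ attain $V_j(t,x)$ and let $H$ attain $V_{j'}(t',x')$. Then $G\cup H$ is a candidate for $V_j(t',x)$, and $G\cap H$ is a candidate for $V_{j'}(t,x')$. We have $B(G)+B(H)=B(G\cup H)+B(G\cap H)$, so it remains to compare the integrals.

At each time, the numbers $c_G-x$ and $c_H-x'$ have the same sum as $c_{G\cup H}-x$ and $c_{G\cap H}-x'$. The largest of these four numbers is $c_{G\cup H}-x$. Convexity of $z\mapsto z^+$ therefore gives
$$(c_G-x)^++(c_H-x')^+\le(c_{G\cup H}-x)^++(c_{G\cap H}-x')^+ .$$
Integrate this over $[0,t)$. Over $[t,t')$, integrate $(c_H-x')^+\le(c_{G\cup H}-x)^+$. Adding the two results proves (a).

(b) The first claim follows from (a) and $V_{n+1}(t,x)=t(-x)^+$. For $x\ge\mu$, (1) and (2) give $V_j(t,x)=0$ for all $t$.

(c) For $t\in[r_j,d_j]$, define
$$U(t,x)=\max_{G\subseteq\{j+1,\dots,n\}}\left\{\int_{r_j}^t(c_G(s)-x)^+ds-B(G)\right\}.$$
None of the jobs $j,\dots,n$ is released before $r_j$. In particular, $V_{j+1}(t,x)=r_j(-x)^++U(t,x)$.

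The window of $j$ contains all of $[r_j,t)$. Hence including $j$ in $G$ lowers the capacity by $w_j$ throughout $[r_j,t)$, at a cost of $w_jb_j$. Thus
$$V_j(t,x)=r_j(-x)^++\max\{U(t,x),\ U(t,x-w_j)-w_jb_j\}.$$
Fix $x$ and put $D(t)=U(t,x-w_j)-U(t,x)$. The last identity becomes
$$V_j(t,x)=r_j(-x)^++U(t,x-w_j)-\min\{D(t),w_jb_j\}.$$
Taking increments over $S=[t,t')\subseteq I_j$ gives
$$e_j(S,x)=\min\{D(t'),w_jb_j\}-\min\{D(t),w_jb_j\}.$$
By (a), $D(t')-D(t)=\Delta_{j+1}(S,x-w_j)-\Delta_{j+1}(S,x)\ge0$, so $e_j(S,x)\ge0$. Since $D(r_j)=0$, the sum over $\mathcal P$ telescopes to $\min\{D(d_j),w_jb_j\}\le w_jb_j$. ∎

### 2.2 Proof of Theorem 2

For every slot $S$, define

$$f_j(S,x)=\min\Bigl\{|S|,\ \frac{\Delta_j(S,x)}{M}\Bigr\},\qquad
y_j(S)=\int_{\mathbb R}\bigl(f_j(S,x)-f_{j+1}(S,x)\bigr)\,dx. \tag{3}$$

By Lemma 3(a) and (b), each $f_j(S,\cdot)$ is nonincreasing, equals $|S|$ for $x\le-M$, and equals $0$ for $x\ge\mu$. So the integral is finite. Lemma 3(a) also gives $f_j\ge f_{j+1}$. Hence $y_j(S)\ge0$ for *every* $j$, including jobs whose deadlines have passed. We allocate $y_j(S)$ only when $S\subseteq I_j$.

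**The rule is online.** Let $S=[t,t')$. A job released at or after $t'$ affects no overload at time $t$ or $t'$. Since $S$ is a slot, every other job is released by time $t$.

**Property (ii).** All the $y_j(S)$ are nonnegative, so
$$\sum_{j:\,S\subseteq I_j}y_j(S)\le\sum_{j=1}^ny_j(S)=\int_{-M}^{\mu}\bigl(f_1(S,x)-f_{n+1}(S,x)\bigr)dx\le(\mu+M)|S|-\frac M2|S|.$$
The last step uses $f_1\le|S|$, and $f_{n+1}(S,x)=|S|(-x)^+/M$ for $x\ge -M$.

**Property (i).** Let $S\subseteq I_j$. The function $f_{j+1}(S,\cdot)$ falls from the constant $|S|$ to the constant $0$, so
$$\int_{\mathbb R}\bigl(f_{j+1}(S,x-w_j)-f_{j+1}(S,x)\bigr)dx=w_j|S|.$$
Subtracting (3) gives
$$w_j|S|-y_j(S)=\int_{\mathbb R}\bigl(f_{j+1}(S,x-w_j)-f_j(S,x)\bigr)dx .$$
The integrand vanishes outside $[-M,\mu+w_j]$. The map $z\mapsto\min\{|S|,z/M\}$ is nondecreasing and $(1/M)$-Lipschitz. By Lemma 3(c), the integrand therefore lies between $0$ and $e_j(S,x)/M$. Thus

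$$0\le w_j|S|-y_j(S)\le\frac1M\int_{-M}^{\mu+w_j}e_j(S,x)\,dx. \tag{4}$$

This proves (i).

**Property (iii).** Summing (4) over $\mathcal P$ and applying Lemma 3(c) gives

$$\sum_{S\in\mathcal P}\bigl(w_j|S|-y_j(S)\bigr)\le\Bigl(1+\frac{\mu+w_j}{M}\Bigr)w_jb_j. \tag{5}$$

It remains to remove the term $w_j/M$. For the analysis only, replace $j$ by $k$ consecutively numbered copies, each with window $I_j$, budget $b_j$ and width $w_j/k$. Condition (1) is unchanged.

For any fixed choice of later jobs, the expression that defines the overload is convex in the number of copies included in $G$. It is therefore maximized by including all copies or none. So the overload function indexed by the first copy is $V_j$, and the one following the last copy is $V_{j+1}$. By (3), the allocations of the copies sum to $y_j(S)$.

Now apply (5) to each copy and add. The left side of (5) is at most $\bigl(1+(\mu+w_j/k)/M\bigr)w_jb_j$. Letting $k\to\infty$ proves (iii). ∎

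## 3. A volume lemma

We return to machine minimization. Give job $j$ the parameters
$$w_j=\min\Bigl\{1,\frac{2p_j}{|I_j|}\Bigr\},\qquad L_j=\min\Bigl\{\ell_j,\frac{|I_j|}2\Bigr\},\qquad b_j=\frac35L_j,\qquad\sigma_j=\min\{p_j,\ell_j\}.$$
Checking the cases $p_j\le\ell_j$ and $p_j>\ell_j$ gives

$$w_jL_j=\sigma_j,\qquad 2L_j-\ell_j=\sigma_j,\qquad w_j|I_j|=p_j+\sigma_j. \tag{6}$$

To verify (1), we stretch a set of times by pushing volume forward and backward.

**Lemma 4.** Let $T$ be a finite union of bounded intervals, and let $0<\theta\le1$. There is a finite union of intervals $T_\theta\subseteq\mathbb R$ with $|T_\theta|\le(2/\theta-1)|T|$ such that every interval $I=[r,d)$ satisfies
$$|T_\theta\cap I|\ge\min\{|I|,\ |T\cap I|/\theta\}.$$

*Proof.* Consider a fluid queue that receives work at rate $1/\theta$ during $T$ and serves it at rate $1$. Let $F^{\rightarrow}$ be the set of times at which the server is busy. It is a finite union of intervals, contains $T$, and has length $|T|/\theta$. Define $F^{\leftarrow}$ in the same way with time reversed, and let $T_\theta=F^{\rightarrow}\cup F^{\leftarrow}$. Both sets contain $T$, which gives the bound on $|T_\theta|$.

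If $I\subseteq T_\theta$, we are done. Otherwise choose $s\in I\setminus T_\theta$. The forward queue is empty at $s$, so all work that arrives in $[r,s)$ is served in $[r,s)$. Hence $|F^{\rightarrow}\cap[r,s)|\ge|T\cap[r,s)|/\theta$. Symmetrically, $|F^{\leftarrow}\cap[s,d)|\ge|T\cap[s,d)|/\theta$. Add the two inequalities. ∎

**Lemma 5.** If the jobs are feasible on $m$ machines, then these widths and budgets satisfy (1) with $\mu=3.42\,m$.

*Proof.* Fix $T$. Put $a_j=|T\cap I_j|$ and
$$h_j(\theta)=\bigl(\min\{|I_j|,a_j/\theta\}-\ell_j\bigr)^+ .$$
In a feasible schedule, job $j$ is unprocessed for only $\ell_j$ time units of its window. By Lemma 4, it receives at least $h_j(\theta)$ units of processing during $T_\theta$. Hence $\sum_jh_j(\theta)\le m(2/\theta-1)|T|$, and

$$\sum_j2\int_{3/10}^1h_j(\theta)\,d\theta\le\Bigl(4\ln\frac{10}3-\frac75\Bigr)m|T|\le3.42\,m|T| .$$

It suffices to show, for each job, that
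$$2\int_{3/10}^1h_j(\theta)\,d\theta\ge w_j(a_j-b_j)^+ .$$
We drop the index $j$ and assume $a>b=3L/5$, since otherwise there is nothing to prove.

*Case $a\le2L$.* Then $L>0$ and $3/10<a/(2L)\le1$. For $\theta\le a/(2L)$, both $a/\theta$ and $|I|$ are at least $2L$. So $h(\theta)\ge2L-\ell=wL$ by (6). Therefore
$$2\int_{3/10}^1h(\theta)\,d\theta\ge2wL\Bigl(\frac a{2L}-\frac3{10}\Bigr)=w(a-b).$$

*Case $a>2L$.* Then $L<|I|/2$, so $L=\ell$ and $w=1$. For all $\theta\le1$ we have $h(\theta)\ge a-\ell$. Since $a>2\ell$,
$$2\int_{3/10}^1h(\theta)\,d\theta\ge\frac75(a-\ell)\ge a-\frac35\ell=w(a-b).\qquad∎$$

## 4. Allocations that complete every job

Let $m(t)$ be the offline optimum for the jobs released by time $t$. Put $K(t)=6m$ if $m$ is known, and $K(t)=17\,m(t)$ otherwise.

**Proposition 6.** In both settings there is an online allocation rule such that:

- **(A1)** $0\le y_j(S)\le w_j|S|\le|S|$ for every slot $S\subseteq I_j$.
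- **(A2)** $\sum_{j:\,S\subseteq I_j}y_j(S)\le K(t)|S|$ for every slot $S=[t,t')$.
- **(A3)** $\sum_{S\in\mathcal P}y_j(S)\ge p_j+\sigma_j/430$ for every finite partition $\mathcal P$ of $I_j$ into slots.

*Proof. Known $m$.* By Lemma 5, we may apply Theorem 2 with $\mu=3.42\,m$ and $M=5.16\,m$. Since $\mu+M/2=6m$, we obtain (A1) and (A2). By (6), the total shortfall of job $j$ is at most
$$\Bigl(1+\frac{3.42}{5.16}\Bigr)\cdot\frac35\,\sigma_j=\frac{429}{430}\,\sigma_j .$$
Since $w_j|I_j|=p_j+\sigma_j$, this gives (A3). The argument needs only that $m$ is an upper bound on the optimum.

*Unknown $m$.* Let $m_j\ge1$ be the optimum for jobs $1,\dots,j$, which is known at time $r_j$. Put $q=21/20$, and for integers $i\ge0$ define the class
$$J_i=\{j:\ m_j\le q^i<q^{20}m_j\}.$$
Every job lies in exactly 20 classes. A nonempty class $J_i$ is feasible on $\lfloor q^i\rfloor$ machines, because it is contained in $\{1,\dots,j\}$ for its last job $j$.

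Run the rule for known $m$ on each class $J_i$, with parameter $\lfloor q^i\rfloor$. A slot of the whole instance is a slot of every class. Give each job the average of its 20 allocations. Averaging preserves (A1) and (A3).

Every class that is nonempty at time $t$ has $q^i<q^{20}m(t)$. Summing a geometric series, the total allocation in $S=[t,t')$ is at most
$$\frac{6}{20}\,q^{20}m(t)\,\frac q{q-1}\,|S|=6q^{21}m(t)|S|\le16.72\,m(t)|S|.$$
This proves (A2). ∎

## 5. From allocations to schedules

We now prove Theorem 1. Amounts that satisfy (A1) and (A2) can be scheduled within $S$ on $K(t)$ machines by McNaughton's wrap-around rule [9]. Lay the amounts end to end, cut the result into pieces of length $|S|$, and give each piece to one machine. No job overlaps itself, because no amount exceeds $|S|$.

If a job finishes early, any further time assigned to it is left idle. The allocation rule takes no account of completions.

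For integer input, the unit intervals are slots. Using them and applying (A3) already gives the machine bounds of Theorem 1. It remains to handle real release dates and to obtain polynomial running time.

### 5.1 Real-valued input

The algorithm works in rounds, and waits for the next release whenever no window contains the current time. Suppose a round starts at time $t$, when $k$ jobs have been released. Let $d$ be the earliest deadline after $t$ among these jobs.

The algorithm chooses an interval $S=[t,t')$ with $t'\le d$. It computes the allocations for $S$ in the instance released so far and starts the wrap-around schedule. If a job is released at a time $s\in(t,t')$, the round is *interrupted* and a new round starts at $s$. The intervals actually executed partition every window into slots of the full instance.

An uninterrupted round assigns exactly $y_j(S)$ to job $j$. Consider an interrupted round, with executed part $S'=[t,s)$. We claim that it assigns job $j$ at least $y_j(S')-R_j(S)$, where
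$$R_j(S)=\min\{w_j|S|,\ |S|-y_j(S)\}.$$
For the first term of the minimum, the assigned time is nonnegative and $y_j(S')\le w_j|S|$. For the second, the assigned time is at least $|S'|-(|S|-y_j(S))$, and $y_j(S')\le|S'|$.

Call $S$ *safe* if every job $j$ with $t\in I_j$ satisfies
$$R_j(S)\le\frac{\sigma_j}{430\,k(k+1)} .$$
At most one round is interrupted for each value of $k$, and $\sum_{k\ge1}1/(k(k+1))=1$. So if all interrupted rounds are safe, job $j$ loses at most $\sigma_j/430$ in total. By (A3), it then finishes by its deadline.

If $\sigma_j=0$, then $\ell_j=0$. In that case (A1) and (A3) force $y_j(S)=|S|$, so $R_j(S)=0$. All other jobs have $R_j(S)\le|S|$. Hence the choice
$$|S|=\min\Bigl\{d-t,\ \min_{j:\ t\in I_j,\ \sigma_j>0}\frac{\sigma_j}{430\,k(k+1)}\Bigr\}$$
is safe, where an empty minimum is $+\infty$. Every round either ends at a release date or deadline, or has length at least a positive constant that depends only on the instance. So there are finitely many rounds. This proves Theorem 1 for real-valued input.

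### 5.2 Polynomial time for integer input

**The number of rounds.** We use rounds with integer endpoints, grouped into *steps*. A step that starts at time $t$ proceeds as follows.

- If $[t,d)$ is safe, run it as one round.
- Otherwise, find an integer $u\in[t,d)$ such that $[t,u)$ is safe or empty, and $[t,u+1)$ is unsafe. Run $[t,u)$ if it is nonempty, and then run $[u,u+1)$.

A new release ends the step immediately. Bisection finds $u$ by maintaining one safe and one unsafe endpoint, so safety need not be monotone. Unit rounds cannot be interrupted. Thus all interrupted rounds are safe, and all deadlines are met.

At most $2n$ steps end at a release date or deadline. Every other step covers an unsafe interval $[t,u+1)$. These intervals are pairwise disjoint slots of the full instance.

For any family of disjoint slots in $I_j$, we have $\sum_SR_j(S)\le2\sigma_j$:

- If $p_j\le\ell_j$, the sum is at most $w_j|I_j|=2\sigma_j$.
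- If $p_j>\ell_j$, extend the family to a partition of $I_j$. Then (A1) and (A3) give $\sum_S(|S|-y_j(S))\le\ell_j=\sigma_j$.

Each job can therefore violate the safety condition in at most $860\,n(n+1)$ of these intervals. Hence there are $O(n^3)$ steps.

**Computing the allocations.** The values $m_j$ can be computed by maximum flow [10]. It remains to evaluate (3), for which we compute the whole function $V_j(t,\cdot)$.

Cut $[0,t)$ at all release dates and deadlines into $N\le2n+1$ elementary intervals. In (2) it suffices to consider unions of these intervals, because each $c_G$ is constant on each of them. For fixed $x$, the maximization over $(G,T)$ is a maximum-weight closure problem with the following nodes:

- a node of weight $-w_ib_i$ for each job $i\ge j$;
- a node of weight $-x|E|$ for each elementary interval $E$;
- a node of weight $w_i|E|$ for each pair with $E\subseteq I_i$, which requires the nodes $i$ and $E$.

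One minimum-cut computation solves this problem [11].

The function $C(T)=\sum_{i\ge j}w_i(|T\cap I_i|-b_i)^+$ is supermodular, since each term is a convex function of a measure. Let $T$ and $T'$ be optimal in (2) for capacities $x<x'$, respectively. Replacing them by $T\cup T'$ and $T\cap T'$ raises the sum of the two objectives by at least $(x'-x)|T'\setminus T|$. Hence $T'\subseteq T$.

It follows that the convex function $V_j(t,\cdot)$ has at most $N+1$ linear pieces. The line-intersection method of Eisner and Severance [12] finds all pieces with $O(N)$ evaluations. The integrand in (3) is then an explicit piecewise-linear function whose rational coefficients have polynomial bit length. So $y_j(S)$ can be computed exactly in polynomial time. This completes the proof of Theorem 1. ∎

## 6. Conclusion

The optimal competitive ratio for preemptive online machine minimization is a constant. When $m$ is known, it lies between $5/4$ and $6$. Its exact value remains open.
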